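# The spherical class conjectures at the prime two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every pointed space $X$, the mod 2 Hurewicz map $\pi_*QX\to H_*QX$ vanishes in positive degrees on classes of Adams filtration greater than two. We prove Hưng's conjecture that the Lannes–Zarati homomorphism vanishes in positive stems for all $s>2$. Its proposed extension to all unstable modules is true for $s\ge4$ and false for $s=3$. Eccles's conjecture is true for suspensions and false for $BSO(3)$.

## 1. Introduction

Throughout, coefficients are $\mathbb F_2$ and $A$ is the Steenrod algebra. Kechagias [Ke], following Madsen and Mùi, identifies the map imposing the Dyer–Lashof Adem relations with the dual of the inclusion of Dickson invariants into Borel invariants. The central question behind such calculations is to find the image of the Hurewicz map $h:\pi_*^sX=\pi_*QX\to H_*QX$ in positive degrees. There are three standard conjectures.

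1. **The generalized spherical class conjecture** (Hưng [HT, HP]). For every pointed CW complex $X$, $h$ vanishes in Adams filtration $>2$. For $X=S^0$ this is the filtration form of Curtis's conjecture [Cu].
2. **Eccles's conjecture** (see [Z]). For connected $X$ of finite type, $h$ vanishes in Adams filtration $>1$.
3. **The algebraic spherical class conjecture** (Hưng [H1, HT]). The Lannes–Zarati homomorphism $\mathrm{Ext}_A^{s,s+i}(M,\mathbb F_2)\to(\mathbb F_2\otimes_AR_sM)_i^*$ vanishes for $s>2$ and $i>0$. This was conjectured first for $M=\mathbb F_2$, and later for all unstable $M$.

**Previous results.** For $M=\mathbb F_2$, Conjecture 3 was known for $s=3$ [H1], $s=4$ [H3] and $s=5$ [HQT], and on decomposables [HPe]. Hưng and Powell [HP] proved it for all $M$ on the image of Singer's transfer. Kuhn [K3] proved that Adams filtration $s$ forces Dyer–Lashof weight at least $2^s$, as announced by Lannes and Zarati. Eccles and Zare [EZ] constrained the possible spherical classes for $S^0$.

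I recall an announcement of Conjectures 1 and 2 for spheres in OpenAI's October 2026 collection of manuscripts, but have not been able to confirm or consult it. I do not use it, and I claim no priority for those cases.

**Theorem A.** *For every pointed CW complex $X$, $h$ vanishes in positive degrees on classes of Adams filtration at least 3.*

**Theorem B.** *If $X$ is a suspension, $h$ vanishes on classes of Adams filtration at least 2. On the other hand, some $f\in\pi_8^sBSO(3)$ of Adams filtration 2 has $h(f)\neq0$.*

**Theorem C.** *Let $M$ be an unstable module. The $s$-th Lannes–Zarati homomorphism vanishes in positive stems in each of the following cases:*

- *(a) $s\ge2$ and $M$ is a suspension;*
- *(b) $s\ge3$ and $M$ is an unstable algebra, with or without unit, for example $\mathbb F_2$ or $\tilde H^*X$;*
- *(c) $s\ge4$ and $M$ is arbitrary.*

*It is nonzero for $s=3$, in stem 8, for the subquotient $\langle t,t^2,t^4,t^8\rangle$ of $H^*\mathbb RP^\infty$.*

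The method is to reduce everything to $\mathrm{Tor}_2$ or $\mathrm{Tor}_1$ with large coefficient modules. There we show that halving degrees loses no information, which permits induction. Detecting a square by $Sq^{d+1}$ in a mapping cone is a standard device in work on Curtis's conjecture. Theorem A does not follow formally from Theorem C, because Hurewicz images can jump in weight, so it is proved separately in §§5–8.

## 2. Singer functors and a reduction

Write $H_s(M)_\ell=\mathrm{Tor}^A_{s,\ell}(\mathbb F_2,M)$, computed by the bar complex, and write $\sim$ for "homologous". Let $F(n)$ be the free unstable module on $\iota_n$, and let $\Phi$ be the doubling functor. In an unstable module put $x^2=Sq^{|x|}x$ and $Sq_1x=Sq^{|x|-1}x$. For $n\ge 1$ there is an exact sequence
$$0\to\Phi F(n)\to F(n)\to\Sigma F(n-1)\to0 .$$

Let $D[s]=\mathbb F_2[c_{s,0},\dots,c_{s,s-1}]$ be the Dickson algebra, with $|c_{s,i}|=2^s-2^i$. Put $c_{s,s}=1$, $\omega_s=c_{s,0}$ and $C_s=\sum_{i\le s}c_{s,i}$.

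Let $\mathrm{St}\,x=\sum t^{|x|-i}\otimes Sq^ix$, with $s$-fold iterate $\mathrm{St}_s$. The Singer functor $R_sM$ is the free $D[s]$-module on $\mathrm{St}_sM$. Put $R=R_1$. We use the following standard facts [LZ, HP].

- $R_s$ is exact, $R_{a+b}M\subset R_aR_bM$, and $R_s\Sigma M=\Sigma\,\omega_sR_sM$.
- In $R(R_{s-1}M)$ we have $\omega_s=t\,\mathrm{St}\,\omega_{s-1}$. Reduction mod $t$ gives a surjection $\pi:R_sM\to\Phi R_{s-1}M$ with kernel $\omega_sR_sM$.
- The total square satisfies
$$Sq\,\mathrm{St}_sx=\sum_iC_s^{|x|-i}\,\mathrm{St}_s(Sq^ix),\qquad Sq\,\omega_s=C_s\omega_s.\tag{1}$$
In particular $Sq_1\mathrm{St}_sx=\omega_s\mathrm{St}_s(Sq_1x)$ and $Sq_1\omega_s=c_{s,1}\omega_s$.

**The transfer.** Summing over the $2^s-1$ cosets of the stabilizer of $t$ in $GL_s$ gives a retraction $\tau:R(R_{s-1}M)\to R_sM$. It is linear over $A$ and over $D[s]$, and it satisfies
$$\tau z\equiv z\pmod t,\qquad \tau(tz')=0\quad(z'\in R_sM,\ s\ge2).\tag{2}$$
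Indeed, the cosets are indexed by the nonzero linear forms $v$. For $v\ne t$, a transvection that is the identity mod $t$ exchanges the terms indexed by $v$ and $v+t$. This gives the first formula. The second holds because $\sum v=0$.

**The Lannes–Zarati map.** For $i>|x|$ write $(i;x)=t^{i-|x|-1}\mathrm{St}\,x$, and iterate this notation. Since $c_{2,1}=t^2+\mathrm{St}\,t$, the module $R_2M$ is spanned by the elements
$$\omega_2^ec_{2,1}^k\mathrm{St}_2x=\sum_j\binom kj(2m-1-k+j,\ m-j;\ x),\qquad m=|x|+e+k+1.\tag{3}$$
The corresponding sums $\sum_j\binom kjSq^{2m-1-k+j}Sq^{m-j}$ are Adem relations. We therefore have a map
$$\varphi_s^M:R_sM\to H_s(M),\qquad \sum(i_1,\dots,i_s;x)\mapsto\sum[Sq^{i_1}|\cdots|Sq^{i_s}]x .$$
Its dual is the Lannes–Zarati homomorphism. This is the chain-level formula of [H2, HT], with Singer's complex [S] included in the bar complex.

**Lemma 2.1.** *Let $s\ge2$ and $r\in R_sM\subset R_{s-1}(RM)$. If $\varphi_{s-1}^{RM}(r)=0$, then $\varphi_s^M(r)=0$. The converse holds for $M=F(n)$.*

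*Proof.* For any nonnegatively graded $A$-module $N$, let $SN$ be spanned by symbols $(i;y)$ of degree $i+|y|$, with $i>|y|$, linear in $y$. Give it the action
$$Sq^a(i;y)=\sum_c\binom{i-c-1}{a-2c}(a+i-c;Sq^cy).$$
This is a submodule of Singer's construction [S]. The functor $S$ is exact, and $\epsilon(i;y)=Sq^iy$ is an $A$-map $SN\to N$. For unstable $M$ we have $SM=\Sigma RM$.

First, $\epsilon_*:H_*(SN)\to H_*(N)$ is zero. If $P\to N$ is a free resolution, then $SP$ resolves $SN$, and $\epsilon:SP\to P$ lands in the $A$-decomposables.

Second, for every $y$,
$$\sum_j\binom kjSq^{2m-1-k+j}(m-j;y)=0.\tag{4}$$
To see this, put $p=m-c-1$. The coefficient of the term containing $Sq^cy$ is the coefficient of $z^{2p+1}$ in
$$(1+z)^{p-k}(1+z+z^2)^k=\sum_i\binom kiz^{2i}(1+z)^{p-i}.$$
It vanishes because $\binom q{2q+1}=0$ for all integers $q$.

Now take $0\to K\to F\to M\to0$ with $F$ free, and a linear section $x\mapsto\tilde x$. Write $r=\sum(i_1,\dots,i_s;x)$. By (3) and (4),
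$$Z=\sum[Sq^{i_1}|\cdots|Sq^{i_{s-1}}](i_s;\tilde x)$$
is a cycle with coefficients in $SF$. It lifts $\varphi^{RM}_{s-1}(r)$. By instability, $\epsilon$ maps $SF$ into $K$. The cycle $\epsilon Z$ represents the image of $\varphi_s^M(r)$ under the isomorphism $H_s(M)\cong H_{s-1}(K)$. If $\varphi^{RM}_{s-1}(r)=0$, then $[Z]$ comes from $H_{s-1}(SK)$, and so $\epsilon_*[Z]=0$.

For $M=F(n)$ take $F=\Sigma^nA$. Then $\epsilon$ induces a surjection $SM\to K/\epsilon SK$. The target is the first derived destabilization of $M$, which is isomorphic to $\Sigma RM$ [LZ]. By finite type, the surjection is an isomorphism. The resulting map $K\to SM$ sends $[\epsilon Z]$ to $\varphi^{RM}_{s-1}(r)$, which proves the converse. ∎

**Lemma 2.2.** *For $s\ge2$ and $|x|=n>0$, we have $\varphi_s(\mathrm{St}_sx)=[Sq^1|\cdots|Sq^1]x^{2^s}$. This class vanishes if $x^{2^s}\in Sq^1M$.*

*Proof.* In a free resolution the left side is represented by $p_s$, where $p_0$ lifts $x$ and $\partial p_j=Sq^{2^{j-1}n+1}p_{j-1}$. Put $p_s'=p_s$, and $p_j'=Sq^{2^{s-1}n}\cdots Sq^{2^jn}p_j$ for $j<s$. Then $p_0'$ lifts $x^{2^s}$. The relation $Sq^{2m}Sq^{m+1}=Sq^{2m+1}Sq^m$ gives $\partial p_j'=Sq^1p'_{j-1}$, which proves the formula. If $x^{2^s}=Sq^1y$, the cycle is the boundary of $[Sq^1|\cdots|Sq^1]y$, with $s+1$ entries. ∎

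We need two more consequences of the Adem relations. If $|w|=d>0$ is divisible by 4, then
$$[Sq^{d+1}]w\sim[Sq^2]Sq_1w+[Sq^d]Sq^1w.\tag{5}$$
For every $y$, the following chain is a boundary:
$$\nabla y=[Sq^2]Sq^3y+[Sq^4]Sq^1y+[Sq^1]Sq^4y .$$

**Lemma 2.3.** *If $u=Sq^1v$ with $|v|\equiv2\pmod4$, then $[Sq^2]\,\omega_2\mathrm{St}_2u$ is zero in $H_1(R_2M)$.*

*Proof.* Take $y=\mathrm{St}_2u+c_{2,1}^2\mathrm{St}_2v$. By (1), $Sq^1y=Sq^4y=0$ and $Sq^3y=\omega_2\mathrm{St}_2u$. So the cycle is $\nabla y$. ∎

## 3. Halving

Let $E\subset A$ be the exterior algebra on the Milnor primitives $Q_i$. Put $T_q(M)=\mathrm{Tor}^E_q(\mathbb F_2,M)$. It is computed by the Koszul complex $M\otimes\Gamma[\sigma_0,\sigma_1,\dots]$, with differential $\sum Q_i\,\partial/\partial\sigma_i$. The quotient $A/\!/E$ is $A$ with degrees doubled, and there is a spectral sequence
$$E^2_{p,q}=\mathrm{Tor}_p^{A/\!/E}(\mathbb F_2,T_qM)\Rightarrow H_{p+q}(M).$$

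Call a module *odd* if it is concentrated in odd degrees. Write the even part of $T_0M$ as $\Phi\bar M$. For even $\ell$ the edge map is the *halving map* $H_p(M)_\ell\to H_p(\bar M)_{\ell/2}$. It replaces $Sq^{2i}$ by $Sq^i$ and kills odd squares.

Evaluation on the generator of $F(1)$ identifies the span of the $Q_i$, under the conjugation action, with $\Sigma^{-1}\Phi F(1)$. Since $F(q)=\Gamma^qF(1)$, it follows that
$$T_q(\Phi M)=\Sigma^{-q}\Phi(M\otimes F(q)).\tag{6}$$

**Lemma 3.1.**

- *(a) $T_0F(n)=\Phi F(n/2)$ for even $n$, and $T_0F(n)$ is odd for odd $n$.*
- *(b) For $q>0$, the map $T_q\Phi F(n)\to T_qF(n)$ is onto. Hence $T_qF(n)$ lies in degrees congruent to $q$ mod 2.*
- *(c) $F(n)\otimes F(2)$ is generated over $A$ in degrees at most $2n+2$.*

*Proof.* The dual of $F(n)$ is the space of homogeneous polynomials of degree $n$ in $q_0,q_1,\dots$, where $|q_i|=2^i$. On it, $Q_i$ acts as $q_0\,\partial/\partial q_{i+1}$. The dual Koszul differential is therefore $q_0\delta$, where $\delta=\sum \sigma_i^*\,\partial/\partial q_{i+1}$.

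Over $\mathbb F_2[q_0,q_1^2,q_2^2,\dots]$, the differential $\delta$ defines a standard Koszul complex. Its cohomology is that ring, in cohomological degree zero. This gives (a). If $q_0w$ is a cocycle of positive cohomological degree, then $\delta w=0$, so $q_0w=q_0\delta u$ is a coboundary. Reduction mod $q_0$ is thus injective on positive cohomology, which is dual to (b).

For (c), recall that $ax\otimes g\equiv x\otimes\chi(a)g$ modulo decomposables. So the elements $\iota_n\otimes g$ generate. Every homogeneous $g\ne0$ in $F(2)$ equals $\chi(Sq^j)\iota_2$ for some $j$, because $\chi(Sq)t=\sum t^{2^i}$. Then $\iota_n\otimes g\equiv Sq^j\iota_n\otimes\iota_2$, which is zero for $j>n$. ∎

**Proposition 3.2.**

- *(a) For even $\ell>4n+2$, halving is injective on $H_2(F(n))_\ell$ and on $H_2(\Phi F(n))_\ell$.*
- *(b) Let $n\ge2$ be even, and let $\ell>4n$ be divisible by 4. Then halving $H_2(\Sigma F(n-1))_\ell\to H_2(\Sigma F(n/2-1))_{\ell/2}$ is injective.*

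*Proof.* (a) For both modules $T_1$ is odd. By (6) and Lemma 3.1, $T_2$ is generated in degrees at most $4n+2$. So $E^2_{1,1}$ and $E^2_{0,2}$ vanish in degree $\ell$.

(b) Let $L$ be the kernel of the surjection $F(n)\to\Phi F(n/2)$. Lemma 3.1 gives an exact sequence
$$0\to T_1\Sigma F(n-1)\to\Phi F(n)\to\Phi F(n/2)\to T_0\Sigma F(n-1)\to0 .$$
The middle map is the double of $\iota_n\mapsto\iota_{n/2}^2$. Hence $T_0=\Phi\Sigma F(n/2-1)$ and $T_1=\Phi L$. Since $T_2\Sigma F(n-1)$ is odd, it suffices to show that $H_1(L)$ vanishes in even degrees greater than $2n$.

Apply the spectral sequence to $L$. The module $T_0L$ is a quotient of $T_1\Phi F(n/2)$, so it is odd. Since $T_1F(n)$ is odd, the even part of $T_1L$ is the cokernel of $T_2F(n)\to T_2\Phi F(n/2)$. By Lemma 3.1(b), we may replace the source by $T_2\Phi F(n)$. By (6), the cokernel is then
$$\Sigma^{-2}\Phi\big(\Sigma F(n/2-1)\otimes F(2)\big)=\Phi\big(F(n/2-1)\otimes F(2)\big).$$
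By Lemma 3.1(c), this is generated in degrees at most $2n$. ∎

For $n\ge0$ and $b\ge1$, define a class in $H_2(F(n))_{4n+2b}$ by
$$\gamma(n,b)=\varphi_2(c_{2,1}^{b-1}\mathrm{St}_2\iota_n)=\sum_j\binom{b-1}j[Sq^{2n+b+j}|Sq^{n+b-j}]\iota_n .$$
By Lucas's theorem, it halves to $\gamma(n/2,b/2)$ when $n$ and $b$ are both even. Otherwise it halves to zero.

**Proposition 3.3.** *Let $M$ be unstable.*

- *(a) $\gamma(n,b)=0$ if $b>1$ and either $n$ or $b$ is odd.*
- *(b) $\varphi_2^{\Sigma M}=0$. Equivalently, $\varphi_2^M$ vanishes on $\omega_2R_2M$.*
- *(c) $\varphi_2^{RM}$ vanishes on $R_2(tRM)$.*
- *(d) $\varphi_1^{tRM}$ vanishes on $\omega_2R_2M\subset R(tRM)$.*

*Proof.* (a) This follows from Proposition 3.2(a).

(b) Multiplying by $\omega_2$ amounts to suspending. So it suffices to show that $\gamma(n,b)$ maps to zero in $H_2(\Sigma F(n-1))$ for all $n\ge1$. For $b=1$, use Lemma 2.2 and the vanishing of squares in a suspension. For $b>1$, part (a) lets us assume that $n$ and $b$ are even. Then use Proposition 3.2(b) and induction on $b$.

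(c) Multiplication $\mathbb F_2[t]\otimes RM\to RM$ is $A$-linear. By (b), it therefore suffices to show that $\gamma(n,b)$ dies under the map $F(n)\to\mathbb F_2[t]\otimes F(n-1)$ given by $\iota_n\mapsto t\otimes\iota_{n-1}$. For $b=1$, use $t^4\otimes\iota^4=Sq^1(t^3\otimes\iota^4)$. By (a), we may now assume that $n$ is even.

The map factors through $F(1)\otimes F(n-1)$. By (b), our class dies in the quotient $\Sigma F(n-1)$, so it comes from $H_2(\Phi F(1)\otimes F(n-1))$. For this last module, $T_0$ and $T_1$ are odd. So the class comes from $T_2$, and hence from $T_2(\Phi F(1)\otimes\Phi F(n-1))$ by Lemma 3.1(b).

Since $E$ acts trivially on $\Phi F(n-1)$, it remains to see that $T_*(t^2\mathbb F_2[t^2])\to T_*(\mathbb F_2[t])$ is zero. For $g\in\Gamma[\sigma_0,\sigma_1,\dots]$, the Koszul boundary of $t^{2i-1}g$ is $t^{2i}\,\partial g/\partial\sigma_0$ plus terms with higher even powers of $t$. Since $\partial/\partial\sigma_0$ is onto, descending induction on $i$ in each degree proves the claim.

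(d) By suspension and naturality, it suffices to treat $r=\omega_2c_{2,1}^{b-1}\mathrm{St}_2\iota_n$ with $M=F(n)$. By (b) and Lemma 2.1, $\varphi_1(r)$ vanishes in $H_1(RF(n))_\ell$, where $\ell=4n+2b+2$.

So it is enough that $H_2(RF(n))_\ell\to H_2(\Phi F(n))_\ell$ be onto. Precompose with the map $F(2n)\to RF(n)$ given by $\iota_{2n}\mapsto\mathrm{St}\,\iota_n$. Both $F(2n)$ and $\Phi F(n)$ halve to $F(n)$. Halving on $H_2(F(2n))_\ell$ is onto, because $T_1F(2n)$ is odd. Halving on $H_2(\Phi F(n))_\ell$ is injective by Proposition 3.2(a). The required surjectivity follows. ∎

## 4. Proof of Theorem C

Part (a) follows from Proposition 3.3(b) and Lemma 2.1, since $R$ takes suspensions to suspensions.

Next consider $\varphi_3$. Put $V=\mathrm{St}_2t$. In $R_2(RM)$ we have
$$c_{3,0}=\omega_2V,\qquad c_{3,1}=\omega_2^2+c_{2,1}V,\qquad c_{3,2}=c_{2,1}^2+V .$$
So for $g\in D[3]$ of positive degree,
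$$g\,\mathrm{St}_3x\equiv g_0^2\,\mathrm{St}_2(\mathrm{St}\,x)\pmod{R_2(tRM)},$$
where $g_0$ lies in the augmentation ideal of $D[2]$. Parts (a)–(c) of Proposition 3.3 show that $\varphi_2^{RM}$ kills this element. Hence $\varphi_3(g\,\mathrm{St}_3x)=0$ by Lemma 2.1.

Suppose next that $n=|x|>0$ is even. Then $Sq_1x=Sq^1Sq^{n-2}x$. By (5) and Lemma 2.3,
$$[Sq^{4n+1}]\mathrm{St}_2x\sim[Sq^2]\,\omega_2\mathrm{St}_2(Sq_1x)\sim0 .$$
Two applications of Lemma 2.1 give $\varphi_3(\mathrm{St}_3x)=0$.

In positive stems, the image of $\varphi_3$ is therefore spanned by the classes $[Sq^1|Sq^1|Sq^1]x^8$ with $|x|$ odd.

In an unstable algebra such an $x$ satisfies $x^8=Sq^1(x^6Sq_1x)$, which gives (b) for $s=3$. In $RM$ every element of odd degree has the form $ty$, and $(ty)^8=Sq^1(t^7y^8)$. So $\varphi_3^{RM}$ vanishes in positive degrees for every $M$. Lemma 2.1 now gives (c), and with it the rest of (b).

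Finally let $M=\langle t,t^2,t^4,t^8\rangle$. Since $\mathrm{Ext}^4_A(\mathbb F_2,\mathbb F_2)$ vanishes in stems 3, 5 and 6, we have $H_4(M/\langle t^8\rangle)_{11}=0$. So the nonzero class $[Sq^1|Sq^1|Sq^1]t^8\in H_3(\langle t^8\rangle)$ stays nonzero in $H_3(M)$. By Lemma 2.2 it equals $\varphi_3(\mathrm{St}_3t)$. ∎

Since $\mathrm{St}_3t=\mathrm{St}_2(\mathrm{St}\,t)$, this example and Lemma 2.1 also show that
$$\gamma(2,1)=[Sq^5|Sq^3]\iota_2\ne0.\tag{7}$$

## 5. An obstruction in $H_1$

A functional is *$A$-annihilated* if it vanishes on $A$-decomposables.

**Lemma 5.1.** *Let $M$ be unstable and let $\xi$ be an $A$-annihilated functional on $(RM)^d$. Suppose a functional $\theta$ on $H_1(tRM)_{2d+1}$ satisfies $\theta([Sq^{d+1}]y)=\xi(y)$ for all $y\in(tRM)^d$. If $\xi(t^a\mathrm{St}\,x)\ne0$, then $a+1$ is the largest power of 2 dividing $d+1$.*

*Proof.* We induct on $d$, and may assume $M=F(n)$ and $x=\iota_n$. The case $a=0$ is clear.

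If $a>0$ is even, then $d$ is even and
$$[Sq^{d+1}]t^a\mathrm{St}\,x\sim[Sq^1]t^{2a}\mathrm{St}(x^2)=[Sq^1]Sq^1\big(t^{2a-1}\mathrm{St}(x^2)\big)\sim0,$$
a contradiction. If $a$ and $n$ are both odd, then $t^a\mathrm{St}\,x=Sq^1(t^{a-1}\mathrm{St}\,x)$, again a contradiction. So let $a$ be odd and $n$ even, and put $N=tRF(n)$.

We have
$$Q_0(t^k\mathrm{St}\,y)=(k+|y|)\,t^{k+1}\mathrm{St}\,y,\qquad Q_{i+1}(t^k\mathrm{St}\,y)\equiv t^{k+1}\mathrm{St}(Q_iy)\pmod{t^{k+2}}.\tag{8}$$
The second formula follows from $Q_{i+1}\mathrm{St}\,y=t\,\mathrm{St}(Q_iy)+t^{2^{i+1}}Q_i\mathrm{St}\,y$. That identity is immediate for one-dimensional classes, extends to their products by the Leibniz rule, and so holds universally.

*Claim: $T_1N$ vanishes in odd degrees.* Filter the Koszul complex by the exponent of $t$ plus the homological degree. In the associated graded complex, (8) holds with equality. A homogeneous 1-cycle of odd degree has the form $\sum\sigma_it^k\mathrm{St}\,y_i$, with $k\ge2$ even.

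Subtract boundaries of $\sigma_0\sigma_it^{k-1}\mathrm{St}\,y$ (for $i>0$) and of $\sigma_0^{[2]}t^{k-1}\mathrm{St}\,y$, with $|y|$ even. This arranges that every nonzero $y_i$ has odd degree. The cycle condition then says that $y_0=0$ and that $\sum_{i>0}\sigma_{i-1}y_i$ is a cycle of even degree for $F(n)$. That cycle bounds, since $T_1F(n)$ is odd. Apply $t^{k-1}\mathrm{St}$ to a bounding chain and raise the index of each $\sigma_i$ by one. The result bounds our cycle, which proves the claim.

Write the odd part of $T_0N$ as $\Sigma\Phi N'$. The claim gives $H_1(N)_{2d+1}\cong H_1(N')_d$.

Let $y\mapsto\bar y$ denote the map $F(n)\to\Phi F(n/2)$. Define $\kappa:RF(n)\to\Sigma\Phi RF(n/2)$ by
$$\kappa(t^{2j+1}\mathrm{St}\,y)=t^j\mathrm{St}\,\bar y,\qquad\kappa(t^{2j}\mathrm{St}\,y)=0 .$$
It is $A$-linear, by the action formula in Lemma 2.1 and Lucas's theorem.

By Lemma 3.1(a), (8), and descending induction on the power of $t$, every odd-degree element of $\ker\kappa$ divisible by $t^{2m+1}$ is $E$-decomposable in $t^{2m}RF(n)$. Taking $m=0$ shows that $\xi=\bar\xi\kappa$ for an $A$-annihilated functional $\bar\xi$. Taking $m=1$ identifies the image of $t^3RF(n)$ in $N'$ with $tRF(n/2)$.

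So $\theta$ induces a functional $\bar\theta$ on $H_1(tRF(n/2))_d$. The pair $(\bar\xi,\bar\theta)$ satisfies the hypotheses with $d+1$ and $a+1$ both halved. Induction finishes the proof. ∎

**Proposition 5.2.** *Let $r\ge2$ and let $\xi$ be an $A$-annihilated functional on $(R_rM)^d$. Suppose a functional $\theta$ on $H_1(\omega_rR_rM)$ satisfies $\theta([Sq^{d+1}]y)=\xi(y)$ for all $y\in(\omega_rR_rM)^d$. Then $\xi$ vanishes on $\omega_rR_rM$.*

*Proof.* By (2), $\tau$ maps $tR(R_{r-1}M)$ into $\omega_rR_rM$. So Lemma 5.1 applies to $\xi\tau$, and $\xi\tau$ is supported on a single power of $t$.

Suppose the conclusion fails. Choose $a\ge1$ maximal such that $\xi(\omega_r^az)=1$ for some $z\in R_rM$. Write $z\equiv\mathrm{St}\,y\pmod t$. Then $\tau\,\mathrm{St}\,y\equiv z\pmod{\omega_r}$, so
$$\xi\tau\big(t^a\mathrm{St}(\omega_{r-1}^ay)\big)=\xi(\omega_r^a\,\tau\,\mathrm{St}\,y)=1 .$$
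The supporting power is therefore $t^a$.

Choose $z'\in R_rM$ with $z'\equiv\mathrm{St}(\omega_{r-1}y)\pmod t$. Then
$$t\,\omega_r^{a-1}z'\equiv t^a\mathrm{St}(\omega_{r-1}^ay)\pmod{t^{a+1}},$$
so $\xi\tau(t\,\omega_r^{a-1}z')=1$. But $\tau$ kills this element by (2). ∎

## 6. The leading term of a spherical class

In §§6–7, $X$ is connected and of finite type, and $M=\tilde H^*X$. Let $D_kX$ be the $k$-th extended power. The James–Hopf maps $J_k:QX\to QD_kX$ identify $\tilde H^*QX$ with $\bigoplus_k\tilde H^*D_kX$ as an $A$-module. Call $k$ the *weight*, and let $W_k$ be the sum of the terms of weight at most $k$. Put $V_i=(\mathbb Z/2)^i$. We use four standard facts.

**(T1)** [CLM, AK] We have $W_iW_j\subset W_{i+j}$, and the associated graded algebra is exterior. Its indecomposables lie in weights $2^s$. There, the diagonal restriction $\delta:\tilde H^*D_{2^s}X\to H^*BV_s\otimes M$ identifies them with $R_sM$. Cohomology suspension preserves the filtration and induces the inclusion $R_s\Sigma M=\Sigma\,\omega_sR_sM\subset\Sigma R_sM$.

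**(T2)** [CLM, CCMT] Given a finite set of *points* $p$, with *types* $i(p)\ge0$, there is a structure map $\prod_p(BV_{i(p)}\times X)\to QX$. These maps jointly detect cohomology. A class in $\tilde H^*D_kX$ pulls back to the sum of its restrictions to those subsets of points with $\sum2^{i(p)}=k$.

**(T3)** [K1] For $y\in\tilde H^*D_kX$, the class $J_k^*(t^jy^{\otimes2})$ lies in $W_{2k}$. Its component of weight $2k$ is the transfer $\mathrm{tr}(t^jy^{\otimes2})$. When $k$ is a power of 2, the double coset formula gives $\delta\,\mathrm{tr}(t^jy^{\otimes2})=\tau(t^j\mathrm{St}\,\delta y)$.

**(T4)** [AK, K2] Let $P_kY$ be the Goodwillie tower of $\Sigma^\infty\Omega^\infty Y$. Then $H^*P_k\Sigma^\infty X=W_k$. The spectrum $P_2Y$ is the fibre of a natural map $Y\to\Sigma D_2Y$. In cohomology this map kills transfers and sends $t^jy^{\otimes2}$ to $Sq^{|y|+j+1}y$. Correspondingly, suppose the stable adjoint of $g:S^N\to QZ$ is zero in cohomology. Then in degree $N+1$ of its cofibre, $Sq^{|y|+j+1}y=g^*(t^jy^{\otimes2})\,e$, where $e$ is the class of the attached cell.

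By (T2), we may write classes on $QX$ as symmetric expressions in the points. For $a\in\omega_iR_iM$, let $\mathsf p(a)$ be the sum of $a$ over all points of type $i$. This is a class in $\tilde H^*D_{2^i}X$: multiply a lift of $a/\omega_i$ by the Euler class of the reduced permutation representation. The map $\mathsf p$ is $A$-linear, and $\delta\mathsf p(a)=a$.

Fix $f:S^N\to QX$. We assume $N\ge2$; the case $N=1$ is trivial, since $H_1QX=H_1X$. Suppose that
$$f^*W_{2^s-1}=0\quad\text{for some }s\ge1,\qquad\text{and put }r=s-1 .$$
Since $f^*$ kills products, $f^*|W_{2^s}$ is given by an $A$-annihilated functional $\lambda$ on $(R_sM)^N$. If $\lambda=0$, then $f^*W_{2^{s+1}-1}=0$ by (T1).

For $k<2^s$, let $\tilde W_k$ be the cohomology of the cofibre of $S^N\to P_k\Sigma^\infty X$. It is an extension of $W_k$ by $\mathbb F_2e$, and so defines a functional $\theta$ on $H_1(W_k)_{N+1}$. By (T3) and (T4), for $y\in\tilde H^*D_kX$,
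$$\theta\big([Sq^{|y|+j+1}]y\big)=\begin{cases}0,&k<2^r,\\ \lambda\tau(t^j\mathrm{St}\,\delta y),&k=2^r.\end{cases}\tag{9}$$
In particular, if $f$ has Adams filtration at least 2, then $f^*W_3=0$.

**Proposition 6.1.** *Let $s\ge2$.*

- *(a) $\lambda$ vanishes on $\omega_sR_sM$.*
- *(b) $\lambda(\mathrm{St}_sx)=0$ whenever $x^2\in Sq^1M$.*
- *(c) If $s\ge3$, then $\lambda$ factors through $\pi^s:R_sM\to\Phi^sM$.*

*Proof.* (a) Let $z\in\omega_sR_sM\subset\omega_2R_2(R_{s-2}M)$. By Proposition 3.3(d), $\varphi_1(z)$ vanishes in $H_1(tR(R_{s-2}M))$. Applying the retraction $\tau$ to the coefficients shows that it vanishes in $H_1(\omega_rR_rM)$. So (9) gives $\lambda(z)=\theta\,\mathsf p_*\varphi_1(z)=0$.

We may therefore assume that $N=2d$ and $\lambda=\xi\pi$, where $\xi$ is an $A$-annihilated functional on $(R_rM)^d$. By (2) and (9),
$$\theta([Sq^{d+1}]y)=\xi(\delta y)\qquad\text{for }y\in\tilde H^dD_{2^r}X.\tag{10}$$

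Let $0\le i<r$, and let $y\in\omega_iR_iM$ satisfy $y^2\in Sq^1(\omega_iR_iM)$. Define
$$y_i=\mathsf p(y),\qquad y_{k+1}=\mathrm{tr}(y_k^{\otimes2}).$$
By (2) and (T3), $\pi^{r-i}\delta y_r=y$. We claim that $\xi(\delta y_r)=0$.

The class $y_i^2$ is the reduction of an integral torsion class. External squares of even-dimensional classes preserve this property, and so do transfers. Hence $y_r^2$ is the reduction of an integral torsion class. That class vanishes on $S^N$, so it extends over the cofibre. Since $d=2^{r-i}|y|$ is even, $Sq^{d+1}y_r=Sq^1(y_r^2)=0$ in the cofibre. By (10), this proves the claim.

The case $i=0$ of the claim is (b).

For $i\ge1$, the hypothesis of the claim holds for every $y=\omega_iz$, because $y^2=Sq^1(c_{i,1}\omega_iz^2)$. Now let $s\ge3$. By (10) and Proposition 5.2, $\xi$ factors through $\Phi R_{r-1}M$. Applying the claim successively for $i=r-1,\dots,1$ gives (c). ∎

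### Products in the cofibre

The diagonal $\Sigma^\infty\Omega^\infty Y\to P_{i_1}Y\wedge\dots\wedge P_{i_m}Y$ factors canonically through $P_kY$ when $k\ge\sum i_l$, because its target is $k$-excisive (compare [AK]). For $m\ge2$, the diagonal $S^N\to S^{mN}$ has a nullhomotopy that is unique up to homotopy. We obtain natural $A$-linear products
$$W_{i_1}\otimes\dots\otimes W_{i_m}\to\tilde W_k .$$
By uniqueness, these products are symmetric. For $m\ge3$, they are unchanged when two factors are replaced by their product.

**Lemma 6.2.** *If $f$ has Adams filtration at least 3, there is an $A$-linear retraction $\tilde W_2\to\mathbb F_2e$ that kills the image of $W_1\otimes W_1$. Consequently $J_2f$ has Adams filtration at least 2, and $f^*W_7=0$.*

*Proof.* Factor $f$ as $S^N\to Y_2\to Y_1\to Y_0=\Sigma^\infty X$, with all three maps zero in cohomology. Let $I_j$ be the image of $H^*Y_j$ in $H^*P_2Y_j$. The maps $D_2Y_{j+1}\to D_2Y_j$ are zero in cohomology. So $H^*P_2Y_j$ maps into $I_{j+1}$, and $I_j$ maps to zero.

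It follows that $S^N\to P_2Y_1$ is zero in cohomology. Let $G$ be the cohomology of its cofibre. Then $\tilde W_2$ maps into the preimage $\tilde I\subset G$ of $I_1$.

The cofibre of $S^N\to Y_1$ has cohomology $H^*Y_1\oplus\mathbb F_2e$ as an $A$-module, because this map has filtration at least 2. This module maps onto $\tilde I$.

By (T4), the kernel of $H^*Y_1\to I_1$ is spanned by the classes $Sq^iy$ with $i>|y|$. These classes vanish in $G$ too. Only degree $N+1$ is in question, and there $|y|<N$. The composite $S^N\to P_2Y_1\to P_2\Sigma^{|y|}H\mathbb F_2$ is null, because $\pi_NK(\mathbb Z/2,|y|)=0$. So $y\in G$ is pulled back from $P_2\Sigma^{|y|}H\mathbb F_2$, where $Sq^i\iota=0$.

Thus the image of $H^*Y_1$ is an $A$-linear complement to $e$ in $\tilde I$, which gives the retraction. It kills products because $W_1$ maps to zero in $H^*Y_1$. The extension $\tilde W_2$ therefore splits, so $J_2f$ has filtration at least 2. By (9), $\lambda=0$ for $s=2$. ∎

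## 7. The remaining classes

**Proposition 7.1.** *If $s\ge3$ and $f$ has Adams filtration at least 3, then $\lambda=0$.*

*Proof.* If $|x|$ is odd, then $x^2=Sq^1Sq_1x$. So by Proposition 6.1, it remains to show that $\lambda(\mathrm{St}_sx)=0$ when $n=|x|$ is even. Put $k=2^r$, $d=kn$ and $w_m=x^{\otimes m}\in\tilde H^*D_mX$. By (9), we must show that $\theta([Sq^{d+1}]w_k)=0$.

**Step 1: products may be discarded.** Let $\tilde{\mathcal P}\subset\tilde W_k$ be the submodule spanned by products of total weight at most $k$. Let $\mathcal P$ be its image in $W_k$.

Choose lifts of exterior generators in (T1). Their square-free monomials form a basis compatible with the weight filtration. In the odd degree $N+1$, a monomial containing a repeated generator $g$ has a further factor. We may replace $g\cdot g$ by $Sq^{|g|}g$ and expand in the basis. This lowers the total weight and leaves at least two factors.

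So $\tilde{\mathcal P}^{N+1}$ is spanned by square-free monomials of length at least two. These are independent in $W_k$, so $e\notin\tilde{\mathcal P}$. Hence $\theta$ factors through $H_1(\mathcal Q)$, where $\mathcal Q=W_k/\mathcal P$.

Let $\mathcal Q_j$ be the image of $W_{2^j}$ in $\mathcal Q$. The same basis shows that $\tilde{\mathcal P}^{N+1}\cap\tilde W_2$ lies in the image of $W_1\otimes W_1$. So, by Lemma 6.2, the extension $\tilde W_k/\tilde{\mathcal P}$ splits over $\mathcal Q_1$. Thus $\theta$ factors through $H_1(\mathcal Q/\mathcal Q_1)$. For the rest of the proof, $\equiv$ between cohomology classes or chains denotes equality in $\mathcal Q/\mathcal Q_1$.

**Step 2: Newton's identities.** By (T2),
$$w(z)=\sum_mw_mz^m=\prod_p\big(1+\mathrm{St}_{i(p)}(x)\,z^{2^{i(p)}}\big).$$
Since $Sq_1(ab)=b^2Sq_1a+a^2Sq_1b$, logarithmic differentiation gives
$$\sum_m(Sq_1w_m)z^{2m}=w(z)^2\sum_{j\ge0,\ c\ge1}\mathsf p\big(\omega_j\mathrm{St}_j(x^{2c-2}Sq_1x)\big)\,z^{c2^{j+1}} .$$
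The same calculation applies to the derivation $Sq^1$, which kills $\mathrm{St}_jx$ for $j\ge1$. We obtain
$$Sq^1w_k\equiv0,\qquad Sq_1w_k\equiv\sum_{j=2}^r\mathsf p(\omega_j\mathrm{St}_ju_j),\qquad u_j=x^{2^{r-j+1}-2}Sq_1x .$$
Each $u_j$ lies in $Sq^1M$ and has degree congruent to 3 mod 4. By (5), it suffices to show that $\theta$ kills each of the cycles
$$Z_j=[Sq^2]\,\mathsf p(\omega_j\mathrm{St}_ju_j),\qquad2\le j\le r .$$
For $j=2$ this follows from Lemma 2.3, because $\mathcal Q_2/\mathcal Q_1$ is a quotient of $R_2M$.

**Step 3: lowering the weight when $j\ge3$.** Put $u=u_j$ and $l=j-2$. Giusti, Salvatore and Sinha [GSS] construct classes $\gamma_{l,m}\in H^*B\Sigma_{m2^l}$ with coproduct $\sum_i\gamma_{l,i}\otimes\gamma_{l,m-i}$. The class $\gamma_{l,2^a}$ restricts to $c_{l+a,a}$ on $V_{l+a}$.

Put $Y_m=\gamma_{l,m}\,u^{\otimes m2^l}$ and $B_a=c_{l+a,a}\mathrm{St}_{l+a}u$. By (T2),
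$$\sum_mY_mz^m=\prod_{a\ge0}\ \prod_{i(p)=l+a}\big(1+B_az^{2^a}\big).$$

Apply (1) and the Steenrod action on the Dickson generators, using $Sq^1u=0$ and the congruence on $|u|$. The only possibly nonzero values of $Sq^1,\dots,Sq^4$ on $B_0,B_1,B_2$ are
$$Sq^1B_1=\omega_{j-1}\mathrm{St}_{j-1}u,\qquad Sq^2B_2=c_{j,1}\mathrm{St}_ju,\qquad Sq^3B_2=\omega_j\mathrm{St}_ju,$$
together with, for $j=3$ only, $Sq^4B_1=\omega_2^2\mathrm{St}_2u$ and $Sq^4B_0$.

Write $B=B_1$ and $B'=Sq^1B$. Logarithmic differentiation gives
$$Sq^3Y_4=\mathsf p(\omega_j\mathrm{St}_ju),\qquad Sq^1Y_4\equiv\mathsf p(BB'),\qquad Sq^4Y_4\equiv\mathsf p(B\,Sq^4B).$$
For $j=3$, the additional term $\mathsf p(B_0^3Sq^4B_0)$ lies in $\mathcal Q_1$ and has been dropped. Therefore
$$Z_j+\nabla Y_4\equiv\mathsf p_*Z',\qquad Z'=[Sq^4]BB'+[Sq^1]B\,Sq^4B .$$

**Step 4: the chain $Z'$.** Put $i=j-1\ge2$ and $u'=Sq_1u$, so that $Sq^1u'=u^2$. We work in the module $\omega_iR_iM$. Formula (1) gives
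$$Sq_1B'=BB'+\omega_i^3\mathrm{St}_iu' .$$
For $y=c_{i,1}\omega_i^2\mathrm{St}_iu'$, it also gives $Sq^1y=\omega_i^3\mathrm{St}_iu'$, $Sq^3y=0$, and
$$Sq^4y=\begin{cases}0,&i\ge3,\\ B\,Sq^4B+\omega_2^4\mathrm{St}_2u',&i=2.\end{cases}$$
Since $\omega_2^4\mathrm{St}_2u'=Sq^1(c_{2,1}\omega_2^3\mathrm{St}_2u')$, the chain $[Sq^1]\,\omega_2^4\mathrm{St}_2u'$ is a boundary. Adding $\nabla y$ to $Z'$ therefore shows that
$$Z'\sim[Sq^4]Sq_1B' .$$

Now $|B'|=d-1$ and $Sq^2B'=0$. Since $8\mid d$, we have the Adem relation $Sq^4Sq^{d-2}=Sq^{d+2}+Sq^dSq^2$. Hence $Z'\sim[Sq^{d+2}]B'$.

The class $\mathsf p(B')$ has weight $2^{j-1}<2^r$. So (9) gives $\theta(Z_j)=\theta([Sq^{d+2}]\mathsf p(B'))=0$. ∎

## 8. Proofs of Theorems A and B

The canonical Adams tower commutes with filtered colimits. For the vanishing statements we may therefore assume that $X$ is finite. The map $h$ is additive and depends only on $\Sigma^\infty X$, so we may treat stable wedge summands separately.

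**Lemma 8.1.** *For $X=S^1$ or $X=\mathbb RP^\infty$, $h$ vanishes in Adams filtration at least 2.*

*Proof.* Every square in $M$ lies in $Sq^1M$. So Proposition 6.1 gives $\lambda=0$ whenever $s\ge3$.

For $s=2$, write $\lambda=\xi\pi$ and consider $\xi(t^a\mathrm{St}\,x)$. It vanishes for $a=0$ by Proposition 6.1(b), and for even $a>0$ by Lemma 5.1.

For odd $a$, the element $t^a\mathrm{St}\,x$ is $A$-decomposable. If $|x|$ is odd, this follows from (8). Otherwise $x=Sq^1x'$ with $|x'|$ odd, and $t^a\mathrm{St}\,x$ differs from $Sq^2(t^a\mathrm{St}\,x')$ by a multiple of $t^{a+2}\mathrm{St}\,x'$. ∎

**Proof of Theorem A.** Stably, $X$ is a wedge of a connected complex and copies of $S^0$. For connected $X$, Lemma 6.2 gives $f^*W_7=0$. Proposition 7.1 and induction on $s$ then give $f^*=0$.

For $S^0$ we use the Kahn–Priddy theorem (see [CCMT]). The map $Q_0S^0\to Q\mathbb RP^\infty$, obtained by looping $J_2:QS^1\to QD_2S^1=Q\Sigma\mathbb RP^\infty$, has a 2-local left homotopy inverse. It is therefore injective in homology. By Lemma 6.2 for $S^1$, it takes Adams filtration at least 3 to filtration at least 2. Now apply Lemma 8.1. ∎

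**Proof of Theorem B for suspensions.** By Lemma 8.1, we may assume that $X=\Sigma X_0$ with $X_0$ connected. Let $f$ have filtration at least 2, and let $f_0\in\pi^s_*X_0$ be its desuspension. Both $f^*$ and $f_0^*$ vanish on $W_3$.

By Proposition 6.1(a), the functional $\lambda$ of $f_0$ for $s=2$ vanishes on $\omega_2R_2\tilde H^*X_0$. By (T1), $f^*W_4=0$. All squares in $\tilde H^*X$ vanish, so Proposition 6.1(b) and (c) give $\lambda=0$ for every $s\ge3$. Hence $h(f)=0$.

**The counterexample.** Let $M=\tilde H^*BSO(3)$, the augmentation ideal of $\mathbb F_2[w_2,w_3]$. The class $w_2$ generates a copy of $F(2)$. Through degree 7, the quotient $M/F(2)$ is the Moore module $\langle w_2^3,Sq^1w_2^3\rangle$. In stem 7, Ext of this Moore module is concentrated in filtration 1.

Hence $H_3(M/F(2))_{10}=0$. By (7), $[Sq^5|Sq^3]w_2$ is nonzero in $H_2(M)$. Choose $z\in\mathrm{Ext}_A^{2,10}(M,\mathbb F_2)$ pairing nontrivially with it.

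Apart from the Moore module, the cells of $M$ of dimension at most 7 lie in dimensions 2 through 6. In stems 1 through 5, $\mathrm{Ext}_A(\mathbb F_2,\mathbb F_2)$ vanishes in filtration at least 4. Thus $\mathrm{Ext}_A^{q,q+7}(M,\mathbb F_2)=0$ for $q\ge4$, and $z$ is a permanent cycle. It is represented by some $f\in\pi_8^sBSO(3)$ of filtration at least 2.

The map $BSO(3)\to BSO$ has an adjoint $\Sigma^\infty BSO(3)\to bso$. Recall that $H^*bso=\Sigma^2A/ASq^3$. Its Adams spectral sequence collapses, and $\pi_8bso=\mathbb Z$ is a tower beginning in filtration 2 (see [K3]).

The cycle $[Sq^5|Sq^3]w_2$ comes from a cycle over $H^*bso$. So $z$ has nonzero image in $\mathrm{Ext}_A^{2,10}(H^*bso,\mathbb F_2)$. It follows that $f$ has filtration exactly 2, and that the composite
$$S^8\xrightarrow{\,f\,}QBSO(3)\to BSO$$
is an odd multiple of a generator. The class $w_8$ is nonzero on this generator [Mi]. Therefore $h(f)\ne0$. ∎

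The same class lives on a sufficiently high finite skeleton of $BSO(3)$. So Eccles's conjecture fails for finite complexes, and the bound in Theorem A is sharp even for connected spaces.
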